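\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Codes of a given size in the hypercube]{Codes of a given size in the hypercube and the freezing of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hard spheres of radius one in the hypercube $\{0,1\}^d$ undergo a first-order freezing transition as $d\to\infty$. It occurs at fugacity $(1+o(1))(\log d)^2/d$, where the density jumps by a factor $(\frac12+o(1))\log d$ and the positions available to a new sphere become an almost perfect code. We find the free energy of both phases and determine, up to a factor $e^{o(m)}$, the number of single-error-correcting codes of every size $m$ up to $1-\eps$ times the Hamming bound. For every fixed radius we count codes up to a factor $e^{O(m)}$ and locate the reduced density at which the fluid phase ends to within an additive constant. The main tool is a mean-field upper bound on the hard-core partition function of a graph with few large negative eigenvalues.
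\end{abstract}

\maketitle

\section{Introduction}

Let $Q_d=\{0,1\}^d$ be the discrete hypercube, and write $N=2^d$ and $L=\log d$. Fix an integer $t\ge1$. A \emph{$t$-error-correcting code}, or simply a \emph{code}, is a subset of $Q_d$ whose Hamming balls of radius $t$ are disjoint. Codes are thus the configurations of hard spheres in the hypercube. They are also the independent sets of the graph $G$ that joins two distinct words at distance at most $2t$. The degree of $G$ and the Hamming bound on the size of a code are
\[
\Delta=\sum_{j=1}^{2t}\binom dj\qquad\text{and}\qquad H=\Big\lfloor N\Big/\sum_{j=0}^t\binom dj\Big\rfloor\,.
\]
Let $\alpha N$ be the largest size of a code. Shortened BCH codes give $\alpha\ge(2d)^{-t}$~\cite{MS}, and for $t=1$ Kabatiansky and Panchenko~\cite{KP} proved that $\alpha N=(1-o(1))H$.

Sapozhenko asked how many codes there are (see~\cite{DMZ}). The subsets of a largest code give the lower bound $2^{\alpha N}$. The following upper bound from~\cite{BTW} matches this for $t=1$, and was later extended to almost the whole range of $t$ by Dong, Mani and Zhao~\cite{DMZ}.

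\begin{theorem}[Balogh, Treglown and Wagner]
The number of codes is at most $2^{(1+o(1))H}$ as $d\to\infty$.
\end{theorem}

We study the finer question of the number $i_m$ of codes of size $m$. For independent sets of $Q_d$ itself this question was answered at every constant density by Jenssen, Perkins and Potukuchi~\cite{JPP}, who expand around the even and odd ground states. Codes have no such short list of ground states, and the expansion around the empty code converges only at low density~\cite{PS}. Between the two extremes one expects the behavior that Alder and Wainwright~\cite{AW} observed in simulations of Euclidean hard spheres: a fluid that freezes, with a jump in density, for purely entropic reasons. We show that this is what happens.

Define the \emph{reduced density} $\rho=m\Delta/N$. If different pairs of words collided independently, then $i_m$ would be about $\binom Nm e^{-m\rho/2}$. This is the fluid formula of high-dimensional liquid theory~\cite{FP,PZ}. Let $W$ be the Lambert function, so that $W(u)e^{W(u)}=u$, and put
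\[
P(u)=W(u)+\tfrac12W(u)^2,\qquad \lam_c=\frac{L^2}{d^t},\qquad \rho_-=W(\lam_c\Delta),\qquad \rho_+=\frac{L^2}{2}\,.
\]
Then $\rho_-=tL+\log L-\log(t\,(2t)!)+o(1)$. Finally let
\[
S(m)=\begin{cases}
\binom Nm e^{-m\rho/2}&\text{if }\rho\le\rho_-,\\[2pt]
\lam_c^{-m}\exp\left[\frac N\Delta P(\lam_c\Delta)\right]&\text{if }\rho_-<\rho<\rho_+,\\[2pt]
\binom Hm&\text{if }\rho\ge\rho_+.
\end{cases}
\]

\begin{theorem}\label{thmCount}
Let $t=1$ and fix $\eps>0$. Uniformly for $1\le m\le(1-\eps)H$,
\[ i_m=e^{o(m)}S(m) \]
as $d\to\infty$.
\end{theorem}

The three ranges are fluid, coexistence and solid. In the middle range $\log S(m)$ is linear in $m$, which is the mark of a first-order transition. To describe the transition directly, let $Z(\lam)=\sum_m i_m\lam^m$, and let $\bI$ be drawn from the hard-core model at fugacity $\lam$, in which a code $I$ has probability $\lam^{|I|}/Z(\lam)$.

\begin{theorem}\label{thmTransition}
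Let $t=1$ and fix $\eps>0$. There is $c>0$ such that the following hold, the estimates for $|\bI|$ both in expectation and with probability $1-o(1)$.
\begin{enumerate}
\item If $\lam\le(1-\eps)\lam_c$, then
\[
\log Z(\lam)=\frac N\Delta\big(P(\lam\Delta)+O(d^{-c})\big),\qquad |\bI|=\frac N\Delta\big(W(\lam\Delta)+O(d^{-c})\big)\,.
\]
\item If $(1+\eps)\lam_c\le\lam=O(1)$, then
\[
\log Z(\lam)=(1+o(1))H\log(1+\lam),\qquad |\bI|=(1+o(1))\frac{\lam}{1+\lam}H\,.
\]
\end{enumerate}
\end{theorem}

The reduced density therefore jumps from about $L$ to about $L^2/2$. Just after the jump the code has only about an $L^2/d$ fraction of the largest possible size, but it is already a crystal. Let $\bF$ be the set of words $v\notin\bI$ for which $\bI\cup\{v\}$ is a code.

\begin{theorem}\label{thmStructure}
Let $t=1$, fix $\eps>0$, and suppose $(1+\eps)\lam_c\le\lam=o(1)$. With probability $1-o(1)$ we have $|\bF|=(1+o(1))H$, and all but $o(N)$ words lie within distance one of exactly one element of $\bF$.
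\end{theorem}

By contrast, at $\lam=(1-\eps)\lam_c$ we have $\E|\bF|=\E|\bI|/\lam=O(H/L)$. Freezing increases the room available for a new sphere by a factor of order $\log d$.

For larger radii we obtain the same picture up to constants.

\begin{theorem}\label{thmGeneral}
For every fixed $t\ge1$ there are $c,C>0$ such that the following hold for large $d$.
\begin{enumerate}
\item $i_m=e^{O(m)}S(m)$ for $1\le m\le cH$.
\item If $\rho\le\rho_--C$, then $i_m=\binom Nm\exp[-m\rho/2+O(md^{-c})]$. If $\rho_-+C\le\rho\le\rho_+$, then this formula fails:
\[ i_m\ge\binom Nm\exp\Big[-\frac{m\rho}2+\frac N{4\Delta}(\rho-\rho_-)^2\Big]\,. \]
\item If $\lam\le c\lam_c$, the conclusions of Theorem~\ref{thmTransition}(1) hold. If $C\lam_c\le\lam\le1$, then $|\bI|=\Theta(\lam H)$ with probability $1-o(1)$.
\end{enumerate}
When $t=1$, part (2) holds for every fixed $C>0$, with $c$ depending on $C$.
\end{theorem}

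For $t\ge2$ we do not prove that the density jumps at a single fugacity. We also do not treat radii proportional to $d$, the regime in which Parisi and Zamponi~\cite{PZ} conjectured a transition out of the liquid phase. Rigorous results in other geometries include crystallization of lattice particles at large fugacity~\cite{JL}, a phase transition for hard disks in the hyperbolic plane~\cite{BMP}, and a first-order transition for the hard-core model on biregular trees~\cite{DST}. We are not aware of an earlier proof of a first-order transition in Hamming space.

\subsection{Methods: containers, localization, and mean-field bounds}

Let $-\theta$ be the least eigenvalue of $G$. The Kleitman--Winston container algorithm~\cite{KW} can be run with a spectral bound on edge densities, as in~\cite{AR}. A careful analysis bounds $\frac\Delta N\log Z$ by the \emph{sum} of a fluid term $P(\lam\Delta)$ and a crystal term $\lam\theta$. A bound of this kind cannot distinguish a jump from a smooth crossover, and our main task is to replace the sum by a \emph{maximum}. This must be done when $\lam\theta$ has order $L^2$, beyond the range $\lam\theta\lesssim1$ in which the least eigenvalue is known to give rapid mixing~\cite{CCCYZ}.

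We stop the container algorithm early and show that inside any resulting container, almost all of the very negative eigenvalues have disappeared. We then prove a mean-field upper bound for every graph with this property. The proof reveals the independent set in a random order, which is a form of the negative-fields localization of Chen and Eldan~\cite{CE}. The idea that a little revealed information controls a low-dimensional subspace comes from Eldan~\cite{Eld}. The mean-field problem is not concave, but a truncation reduces it to Hoffman's inequality without changing the critical constant for $t=1$.

The function $P$ appears in lower bounds for triangle-free graphs in~\cite{DJPR,BHK}. Our fluid lower bound adapts the weight process of Martinsson and Steiner~\cite{MSt} to graphs with small codegrees. See~\cite{CJMS} for the independence number of such graphs and~\cite{Dav} for related free energy bounds.

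Section~\ref{secSpectrum} contains the spectral estimates. Sections~\ref{secUpper} and~\ref{secLower} give the upper and lower bounds. In Section~\ref{secSize} we deduce Theorems~\ref{thmCount}, \ref{thmTransition} and~\ref{thmGeneral}, and in Section~\ref{secStructure} we prove Theorem~\ref{thmStructure}. Throughout, $d$ is large, constants may depend on all fixed parameters, and $c>0$ may change from line to line.

\section{The spectrum of the code graph}\label{secSpectrum}

Let $A$ be the adjacency matrix of $G$. Separating a vector $x$ into its constant part and the orthogonal remainder gives Hoffman's inequality
\begin{equation}\label{eqHoffman}
\langle x,Ax\rangle\ge\frac\Delta N\Big(\sum_vx_v\Big)^2-\theta\|x\|_2^2\,.
\end{equation}
We identify words with subsets of $[d]$ and write $\oplus$ for symmetric difference.

\begin{lemma}\label{lemBasic}
We have $\theta=O(d^t)$, and $\theta\le(d+1)/2$ if $t=1$. Any two distinct vertices of $G$ have $O(d^{2t-1})$ common neighbors.
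\end{lemma}

\begin{proof}
The eigenvalues are $\sum_{j=1}^{2t}e_j(\chi)$ for $\chi\in\{\pm1\}^d$, where $e_j$ is the elementary symmetric polynomial. Write $\sum_i\chi_i=y\sqrt d$. The odd power sums of $\chi$ equal $y\sqrt d$ and the even ones equal $d$. By Newton's identities the eigenvalue is $d^t\big(y^{2t}/(2t)!+O((1+|y|)^{2t-1})\big)\ge-O(d^t)$.

For $t=1$, let $B$ be the $0/1$ matrix of pairs at distance at most one. Then
\begin{equation}\label{eqBall}
B^2=(d+1)\mathrm{Id}+2A\,,
\end{equation}
so $\theta\le(d+1)/2$.

Finally, if $u\oplus T$ is a common neighbor of $u\neq v$, then $|u\oplus v|\le4t$, and either $|T|<2t$ or $T$ meets $u\oplus v$.
\end{proof}

The next lemma gains a power of $d$ in every sufficiently sparse induced subgraph. Counting closed walks to bound the number of large eigenvalues is standard; see~\cite{Kee} for a recent use in the hard-core model. Here we must first remove the large cliques.

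\begin{lemma}\label{lemSpectrum}
Fix $0<\gamma<1/10$ and $K>0$, and let $D=d^{t+1-2\gamma}$. If $G[U]$ has maximum degree at most $D$, then its adjacency matrix $A_U$ has at most $Nd^{-K}$ eigenvalues below $-d^{t-\gamma/2}$.
\end{lemma}

\begin{proof}
We begin with a general estimate. Let $M$ be a symmetric matrix indexed by $U$, supported on pairs at distance exactly $\ell\le2t$, with entries of absolute value at most $b$. Suppose there are $a$ and $\kappa\ge0$ such that, for all $v\in U$, $0\le j\le\ell$ and $|T|=\ell-j$,
\begin{equation}\label{eqExtension}
|\{u:M_{uv}\ne0,\ T\subseteq u\oplus v\}|=O\big(d^{a+\kappa(j-\ell/2)}\big)\,.
\end{equation}
Then for each fixed $k$,
\begin{equation}\label{eqTrace}
\tr M^{2k}=O\big(N(bd^a)^{2k}\big)\,.
\end{equation}
Indeed, in a closed walk of length $2k$ let $j_i$ be the number of coordinates first flipped at step $i$. Each coordinate is flipped an even number of times, so $\sum_ij_i\le k\ell$. There are $O(1)$ choices for the sequence $(j_i)$ and for the previously used coordinates at each step. Multiplying the bounds~\eqref{eqExtension} gives~\eqref{eqTrace}. Note that~\eqref{eqExtension} always holds with $a=\ell/2$ and $\kappa=1$.

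For $z\in Q_d$ let $U_z$ be the set of points of $U$ at distance exactly $t$ from $z$. Call $z$ \emph{heavy} if $|U_z|\ge d^{t-\gamma}$. If $v\in U_z$, then all but $O(d^{t-1})$ points of $U_z$ are at distance $2t$ from $v$. A pair at distance $2t$ lies in $U_z$ for exactly $\binom{2t}t$ values of $z$. Hence each $v\in U$ lies in $U_z$ for at most $O(D/d^{t-\gamma})=O(d^{1-\gamma})$ heavy $z$. Write
\[
A_U=\sum_{z\text{ heavy}}\one_{U_z}\one_{U_z}^{\mathsf T}+\sum_{\ell=0}^{2t}M_\ell\,,
\]
with $M_\ell$ supported on pairs at distance $\ell$. We claim that~\eqref{eqTrace} applies to each $M_\ell$ with $bd^a=O(d^{t-\gamma})$. For odd $\ell$ take $b=1$ and $a=\ell/2$. For even $\ell<2t$ take $b=O(d^{1-\gamma})$ and $a=\ell/2$.

For $\ell=2t$ the entries are $O(1)$, and an entry vanishes when its pair lies in $U_z$ for exactly one heavy $z$. Consider~\eqref{eqExtension} with $|T|=t$. Every $u$ counted there lies in $U_{v\oplus T}$. If $v\oplus T$ is not heavy, there are fewer than $d^{t-\gamma}$ such $u$. If it is heavy, then $u\oplus v$ must contain a second $t$-set $T'$ with $v\oplus T'$ heavy. There are $O(d^{1-\gamma})$ choices for $T'$, and then at most $d^{t-1}$ for $u$. So the count is $O(d^{t-\gamma})$ when $j=t$. It is at most $d^j$ when $j<t$ and at most $D$ when $j>t$. Thus~\eqref{eqExtension} holds with $a=t-\gamma$ and $\kappa=1-\gamma$, proving the claim.

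By the triangle inequality for the Schatten norm, $M=\sum_\ell M_\ell$ has $\tr M^{2k}=O(Nd^{2k(t-\gamma)})$. It therefore has $O(Nd^{-\gamma k})$ eigenvalues below $-d^{t-\gamma/2}$. The same holds for $A_U$, since $A_U-M$ is positive semidefinite. Take $k>K/\gamma$.
\end{proof}

\section{Upper bounds on the partition function}\label{secUpper}

Write $p(\lam)=\frac\Delta N\log Z(\lam)$ and $x_+=\max\{x,0\}$. The main result of this section is the following.

\begin{theorem}\label{thmUpper}
For all $\lam>0$,
\begin{equation}\label{eqSum}
p(\lam)\le P(\lam\Delta)+\theta\log(1+\lam)\,.
\end{equation}
For fixed $0<\gamma<1/10$ and all $\lam\le L\lam_c$,
\begin{equation}\label{eqMax}
p(\lam)\le P(\lam\Delta)+\big(\lam\theta-\tfrac12(1-3\gamma)^2L^2\big)_++O(d^{-\gamma/4})\,.
\end{equation}
\end{theorem}

We deduce it from three lemmas. The first passes to a sparse container, the second replaces its partition function by a mean-field optimization, and the third bounds the optimum.

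Write $Z_\Gamma$ for the partition function of a graph $\Gamma$, at fugacity $\lam$ unless another is shown, and $Z_U$ for that of $G[U]$. Let $\phi(x)=x+x\log(\lam/x)$, with $\phi(0)=0$. This function is concave and has maximum $\phi(\lam)=\lam$. For a graph $\Gamma$ with adjacency matrix $A_\Gamma$, define
\[
\cF_\Gamma(x)=\sum_v\phi(x_v)-\frac12\langle x,A_\Gamma x\rangle\,,\qquad x\in[0,\lam]^{V(\Gamma)}.
\]
For $r>0$ let $\psi(r)=\min\{\log(1+\lam),W(\lam r)/r\}$, and let $\psi(0)=\log(1+\lam)$.

\begin{lemma}\label{lemContainer}
For $0\le D\le\Delta$,
\[
\log Z\le\frac N\Delta\big[(D+\theta)\psi(D)+P(\lam\Delta)-P(\lam D)\big]+\max_U\big\{\log Z_U-\psi(D)|U|\big\}\,,
\]
where $U$ ranges over the sets, including the empty set, for which all degrees in $G[U]$ are less than $D$.
\end{lemma}

\begin{lemma}\label{lemMeanField}
Let $\Gamma$ be any graph on $n$ vertices with maximum degree at most $\Delta$, where $\Delta\ge1$. Let $\vartheta\ge0$, and suppose $A_\Gamma$ has $k$ eigenvalues below $-\vartheta$. Then for $0<\lam\le1$,
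\[
(1-\vartheta\lam)\log Z_\Gamma\le\max_x\cF_\Gamma(x)+4\Delta\sqrt{kn}\,.
\]
\end{lemma}

\begin{lemma}\label{lemOptimum}
Let $w\ge0$, $\mu=\lam e^{-w}$ and $w_1=\max\{w+4\theta\mu,\sqrt{2\lam\theta}\}$. For every $U\subseteq Q_d$,
\[
\max_x\cF_{G[U]}(x)-\mu|U|\le\frac N{2\Delta}w_1^2\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemContainer}]
Since $W(\lam r)/r=\lam e^{-W(\lam r)}$, the function $\psi$ is nonincreasing and satisfies $1+\lam e^{-r\psi(r)}\le e^{\psi(r)}$. Put
\[
r(a)=\max\{D,\Delta a/N-\theta\},\qquad\Psi(a)=\int_0^a\psi(r(s))\,ds\,.
\]
The function $\Psi$ is increasing and concave. Let $R$ be the maximum in the statement. We show by induction on $|U|$ that $\log Z_U\le R+\Psi(|U|)$ for every $U$.

By~\eqref{eqHoffman}, a nonempty $G[U]$ has average degree at least $\Delta|U|/N-\theta$. If all its degrees are less than $D$, it follows that $\Psi(|U|)=\psi(D)|U|$, and the claim holds by the definition of $R$. The same is true when $U$ is empty. Otherwise some vertex $v$ has degree at least $r=r(|U|)$ in $G[U]$. Split $Z_U$ according to whether $v$ is occupied. Induction and concavity give
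\[
Z_U\le e^{R+\Psi(|U|)}\big(e^{-\psi(r)}+\lam e^{-(r+1)\psi(r)}\big)\le e^{R+\Psi(|U|)}\,.
\]
Finally $\frac\Delta N\Psi(N)\le(D+\theta)\psi(D)+\int_D^\Delta W(\lam r)r^{-1}\,dr$, and $P'(u)=W(u)/u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemMeanField}]
Draw $\bI$ from the hard-core model on $\Gamma$ and give its elements independent uniform times in $[0,1]$. Let $J_s$ be the set of elements with time at most $s$, and let $\E_s$ denote expectation given the history up to time $s$. For an independent set $J$, let $\Gamma_J$ be the graph obtained by deleting $J$ and its neighbors, and put $Z_s(J)=Z_{\Gamma_J}((1-s)\lam)$.

Given the history, $\bI\setminus J_s$ follows the hard-core model on $\Gamma_{J_s}$ at fugacity $(1-s)\lam$, and its times are uniform in $(s,1]$. So $J_s$ is a Markov process in which $v$ arrives at rate
\[
x_v(s)=\frac{\E_s\one_{v\in\bI\setminus J_s}}{1-s}=
\begin{cases}\lam Z_s(J_s\cup\{v\})/Z_s(J_s)&\text{if }v\in\Gamma_{J_s},\\0&\text{otherwise.}\end{cases}
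\]
The first expression shows that $x(s)$ is a martingale with $\E\|x(s)\|_1=\E|\bI|$. The second extends it to $s=1$ and shows that $0\le x_v\le\lam$.

Let $g(s)=\E\sum_v\phi(x_v(s))$. Between arrivals, $\log Z_s(J_s)$ has derivative $-\sum_vx_v$. When $v$ arrives it changes by $\log(x_v/\lam)$. Hence $\frac d{ds}\E\log Z_s(J_s)=-g(s)$, and
\begin{equation}\label{eqIntegral}
\log Z_\Gamma=\int_0^1g(s)\,ds\,.
\end{equation}
In particular $\E|\bI|\le\log Z_\Gamma$, since $\phi(x)\ge x$ on $[0,\lam]$.

Let $x^u$ be the value $x$ would take after the arrival of $u$. As $x$ is a martingale, its derivative between arrivals is $-\sum_ux_u(x^u-x)$. Therefore
\[
g'(s)=\E\sum_{u,v\in\Gamma_{J_s}}x_u\big[\phi(x_v^u)-\phi(x_v)-\phi'(x_v)(x^u_v-x_v)\big]\,.
\]
Every bracket is nonpositive by concavity. If $u$ and $v$ are adjacent, then $x_v^u=0$ and the bracket equals $-x_v$. Thus
\begin{equation}\label{eqDerivative}
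g'(s)\le-\E\langle x(s),A_\Gamma x(s)\rangle\,.
\end{equation}

Next we show that the energy on the right cannot decrease much after a short initial period. Let $0<\tau\le s<1$, $y=x(\tau)$ and $\xi=x(s)-y$. Let $\Pi$ be the orthogonal projection onto the $k$ exceptional eigenvectors, so that $A_\Gamma\succeq-\vartheta\,\mathrm{Id}-\Delta\Pi$. We have $\E\|\xi\|_2^2\le\E\|x(s)\|_2^2\le\lam\E|\bI|$. To bound $\Pi\xi$, put
\[
\zeta=(1-s)^{-1}\one_{\bI\setminus J_s}-\tau^{-1}\one_{J_\tau}\,.
\]
Then $\xi=\E_s\zeta-\E_\tau\zeta$. Given $\bI$, the coordinates of $\zeta$ are independent, with mean zero and variance at most $(1-s)^{-1}+\tau^{-1}$. Hence $\E\|\Pi\xi\|_2^2\le\E\|\Pi\zeta\|_2^2\le k((1-s)^{-1}+\tau^{-1})$. Since $\E_\tau\xi=0$,
\[
\E\langle x(s),A_\Gamma x(s)\rangle\ge\E\langle y,A_\Gamma y\rangle-\vartheta\lam\log Z_\Gamma-\Delta k\Big(\frac1{1-s}+\frac1\tau\Big)\,.
\]
Integrate~\eqref{eqIntegral} by parts on $[\tau,1]$. Using~\eqref{eqDerivative} and the bounds $0\le g\le n$ and $0\le\langle y,A_\Gamma y\rangle\le\Delta n$, we get
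\begin{align*}
\log Z_\Gamma&\le\tau n+g(\tau)+\int_\tau^1(1-s)g'(s)\,ds\\
&\le\E\cF_\Gamma(y)+2\tau\Delta n+\vartheta\lam\log Z_\Gamma+2\Delta k/\tau\,.
\end{align*}
Take $\tau=\sqrt{k/n}$, which is less than $1$ because $\tr A_\Gamma=0$. If $k=0$, let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemOptimum}]
For $x\ge0$ write $\tilde x=\min\{x,w_1/\theta\}$. We claim that
\begin{equation}\label{eqPointwise}
\phi(x)-\mu\le w_1\tilde x-\tfrac12\theta\tilde x^2\,.
\end{equation}
If $x\ge w_1/\theta$, the right side is $w_1^2/(2\theta)\ge\lam\ge\phi(x)$. Suppose then that $x<w_1/\theta$. If $x\le8\mu$, the tangent to $\phi$ at $\mu$ gives $\phi(x)-\mu\le wx\le(w_1-\theta x/2)x$. On the remaining interval $[8\mu,w_1/\theta]$ consider the convex function $\phi(x)/x+\theta x/2$. At the left endpoint it equals $1-\log8+w+4\theta\mu\le w_1$. At the right endpoint it is at most $\lam\theta/w_1+w_1/2\le w_1$. This proves~\eqref{eqPointwise}.

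Now let $x\in[0,\lam]^U$, and truncate each coordinate. The entries of $A$ are nonnegative, so $\langle x,Ax\rangle\ge\langle\tilde x,A\tilde x\rangle$. By~\eqref{eqHoffman} and~\eqref{eqPointwise},
\[
\cF_{G[U]}(x)-\mu|U|\le w_1\|\tilde x\|_1-\frac\Delta{2N}\|\tilde x\|_1^2\le\frac N{2\Delta}w_1^2\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thmUpper}}
Lemma~\ref{lemContainer} with $D=0$ gives~\eqref{eqSum}. This implies~\eqref{eqMax} when $\lam\le d^{-t-\gamma/2}$, so assume $d^{-t-\gamma/2}\le\lam\le L\lam_c$. Put $D=d^{t+1-2\gamma}$ and $w=W(\lam D)$. Then
\[
(1-3\gamma)L\le w\le L,\qquad\mu:=\psi(D)=\lam e^{-w}=w/D,\qquad\theta\mu=O(d^{-1/2})\,.
\]
Let $U$ attain the maximum in Lemma~\ref{lemContainer}. Apply Lemma~\ref{lemMeanField} to $G[U]$ with $\vartheta=d^{t-\gamma/2}$, bounding $k$ by Lemma~\ref{lemSpectrum} with $K=10t$. We have $\vartheta\lam\le L^3d^{-\gamma/2}$, and $\log Z_U\le\log Z=O(L^3N/\Delta)$ by~\eqref{eqSum}. Hence
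\[
\log Z_U\le\max_x\cF_{G[U]}(x)+O(d^{-\gamma/4}N/\Delta)\,.
\]
Since $D\mu-P(\lam D)=-w^2/2$, Lemmas~\ref{lemContainer} and~\ref{lemOptimum} give
\[
p(\lam)\le P(\lam\Delta)+\tfrac12(w_1^2-w^2)+O(d^{-\gamma/4})\,,
\]
and~\eqref{eqMax} follows from the definition of $w_1$.\qed

\section{Lower bounds for the fluid and for coexistence}\label{secLower}

We first prove the fluid lower bound for a general graph with small codegrees. In this lemma asymptotic notation refers to $\Delta\to\infty$.

\begin{lemma}\label{lemFluid}
Fix $0<\gamma<1$. Let $\Gamma$ be a graph on $n\ge\Delta^4$ vertices with maximum degree at most $\Delta$, in which any two vertices have at most $\Delta^{1-\gamma}$ common neighbors. If $\Delta^{-1}\le m\Delta/n\le(1-\gamma)\log\Delta$, then the number of independent sets of size $m$ satisfies
\[
\log i_m(\Gamma)\ge m\Big(\log\frac{en}m-\frac{m\Delta}{2n}-O(\Delta^{-\gamma/25})\Big)\,.
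\]
\end{lemma}

\begin{proof}
Put $b=\Delta^{-\gamma/2}$, $\eta=\Delta^{-\gamma/4}$, $\delta=\Delta^{-\gamma/10}$ and $q=(1+\delta)m/n$. Order the vertices, and let $T_v$ be the set of neighbors of $v$ that precede it.

\emph{The process.} Initially every vertex $v$ is active and has weight $a_v=q$. We process the vertices in order. At the turn of $u$, let $\pi_u=a_u$ if $u$ is active and $\pi_u=0$ otherwise, and make $u$ inactive. Select $u$ with probability $\pi_u$. Multiply the weight of each active neighbor of $u$ by $0$ if $u$ was selected, and by $(1-\pi_u)^{-1}$ if not. Then \emph{discard}, that is, make inactive, each active $v$ for which
\begin{equation}\label{eqDiscard}
\sum_{u\in T_v}\pi_u>q|T_v|+\delta\qquad\text{or}\qquad\sum_{u\in T_v,\ u\sim v'}\pi_u>\eta\ \text{ for some }v'\ne v\,,
\end{equation}
the sums being over the vertices processed so far. Weights of inactive vertices do not change. The selected vertices form an independent set $I$.

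If all $\pi_u$ so far are at most $b$, the first rule in~\eqref{eqDiscard} gives
\begin{equation}\label{eqCap}
a_v\le q\exp\big[(1+b)(q|T_v|+\delta+b)\big]\le qe^{q|T_v|+2\delta}\le b\,,
\end{equation}
because $qe^{q\Delta}=O(\Delta^{-\gamma}\log\Delta)$. By induction the process is well defined and~\eqref{eqCap} always holds.

\emph{Moments.} Each $a_v$ is a martingale. Consider the product of the weights of a set $X$ of $j$ vertices. If $u$ has $r\ge1$ active neighbors in $X$, its turn multiplies the expected product by $(1-\pi_u)^{1-r}\le\exp[2\pi_u\binom r2]$. For each pair of vertices, the sum of $\pi_u$ over common neighbors processed while both are active is at most $\eta+b\le2\eta$. Dividing by the accumulated exponential factors gives a supermartingale, so the final weights satisfy
\begin{equation}\label{eqMoments}
\E\prod_{v\in X}a_v\le q^je^{2j^2\eta}\,.
\end{equation}
For distinct nonadjacent $u,v$, the same argument applies if each of the two weights is replaced, at its own turn, by the indicator of selection. Thus $\PP(u,v\in I)\le q^2e^{8\eta}$ for all $u\ne v$.

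\emph{Discarded vertices.} Fix $v$, and let $\QQ$ be the probability measure with density $a_v/q$, where $a_v$ is the final weight. Let $k=\lfloor\Delta^{\gamma/8}\rfloor$ and $T\subseteq T_v$. Expand the $k$th power below, bound repeated factors by $b$, and apply~\eqref{eqMoments}. This gives
\[
\E_\QQ\Big(\sum_{u\in T}\pi_u\Big)^k\le e^8(q|T|+kb)^k\,.
\]
By Markov's inequality, the first event in~\eqref{eqDiscard} has $\QQ$-probability at most $\exp[8-k\delta/(2\log\Delta)]$. The second has $\QQ$-probability at most $e^8\Delta^2((k+1)b/\eta)^k$, since there are at most $\Delta^2$ relevant $v'$ and $q|T|\le b$ for each. Both bounds are smaller than any fixed power of $\Delta$. Therefore $(1-1/\Delta)q\le\E\pi_v\le q$.

\emph{Entropy.} A selection with probability $\pi$ has entropy at least $\pi(\log(e/\pi)-\pi)$. By the chain rule, \eqref{eqCap}, and $\sum_v|T_v|\le n\Delta/2$,
\[
\Ent(I)\ge\sum_v\E\pi_v\cdot\Big(\log\frac eq-q|T_v|-3\delta\Big)\ge m\Big(\log\frac{en}m-\frac{m\Delta}{2n}-O(\delta\log\Delta)\Big)\,.
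\]
The estimates above also give $(1+\delta/2)m\le\E|I|\le(1+\delta)m$ and $\operatorname{var}|I|=O(\eta m^2)$. So $\PP(|I|<m)=O(\Delta^{-\gamma/20})$ and $\E(|I|-m)_+=O(m\Delta^{-\gamma/20})$. For $j\ge m$ we have $i_j(\Gamma)\le i_m(\Gamma)(n/m)^{j-m}$, and for $j<m$ we have $i_j(\Gamma)\le(en/m)^m$. Hence
\[
\Ent(I)\le\log(n+1)+\E\log i_{|I|}(\Gamma)\le\log i_m(\Gamma)+O(m\Delta^{-\gamma/20}\log\Delta)\,,
\]
where we used $m\ge n/\Delta^2\ge\sqrt n$. Comparing the two bounds proves the lemma.
\end{proof}

We return to codes. Write $\sigma=\frac\Delta N\log i_m$, and define the fluid and solid entropies
\[
f(\rho)=\rho\log\frac{e\Delta}\rho-\frac{\rho^2}2,\qquad f_*(\rho)=\rho\log\frac{e\alpha\Delta}\rho\,.
\]

\begin{lemma}\label{lemLower}
If $1/\Delta\le\rho\le1.2\,tL$, then $\sigma\ge f(\rho)-O(d^{-c})$. If $\rho=(1-\beta)\rho_-+\beta\rho_+$ with $0\le\beta\le1$, then
\[
\sigma\ge(1-\beta)f(\rho_-)+\beta f_*(\rho_+)-O(d^{-c})\,.
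\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lemBasic}, Lemma~\ref{lemFluid} applies with $\gamma=1/(3t)$ to every induced subgraph of $G$ on at least $N/d$ vertices. Since $(1-\gamma)\log\Delta\ge1.3\,tL$, the first claim follows.

For the second, suppose first that $d^{-1/4}\le\beta\le1-d^{-1/4}$. Each layer of $Q_d$ has $O(N/\sqrt d)$ words. So for a suitable $r$ the sets $X=\{v:|v|\le r\}$ and $Y=\{v:|v|>r+2t\}$ have sizes $\beta N$ and $(1-\beta)N$, up to factors $1+O(d^{-1/4})$. No edge of $G$ joins $X$ to $Y$, and by averaging, some translate of a largest code has at least $\alpha|X|$ words in $X$. With $m_1=\lfloor\beta\rho_+N/\Delta\rfloor$ we obtain
\[
i_m\ge\binom{\lceil\alpha|X|\rceil}{m_1}\,i_{m-m_1}(G[Y])\,.
\]
Here $m_1=O(L^2d^{-t}\alpha|X|)$ and $(m-m_1)\Delta/|Y|=(1+O(d^{-1/4}))\rho_-$. Stirling's formula and Lemma~\ref{lemFluid} give the claim.

For the remaining $\beta$, the density $\rho$ is within $L^2d^{-1/4}$ of $\rho_-$ or $\rho_+$. Use the first claim or the bound $i_m\ge\binom{\alpha N}m$, respectively, noting that $f$, $f_*$ and their derivatives are $O(L^3)$ near the relevant endpoint.
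\end{proof}

\section{Codes of a given size}\label{secSize}

In this section $C_0$ is an arbitrary fixed positive number if $t=1$, and a sufficiently large constant otherwise. Differentiation shows that
\begin{equation}\label{eqLegendre}
P(\lam\Delta)=\max_{\rho>0}\{f(\rho)+\rho\log\lam\}\,,
\end{equation}
with the maximum at $\rho=W(\lam\Delta)$. We claim that
\begin{equation}\label{eqFluid}
p(\lam)=P(\lam\Delta)+O(d^{-c})\qquad\text{for }\lam\le e^{-C_0}\lam_c\,.
\end{equation}
For the upper bound, Lemma~\ref{lemBasic} lets us choose $\gamma$ so that the middle term of~\eqref{eqMax} vanishes. The lower bound is trivial if $W(\lam\Delta)\le2/\Delta$. Otherwise apply Lemma~\ref{lemLower} with $m=\lfloor W(\lam\Delta)N/\Delta\rfloor$.

For $t=1$ we also claim that
\begin{equation}\label{eqSolid}
\log Z(\lam)=(1+o(1))H\log(1+\lam)\qquad\text{for }\lam_c\le\lam=O(1)\,.
\end{equation}
The lower bound follows from $Z(\lam)\ge(1+\lam)^{\alpha N}$. If $\lam\ge L\lam_c$, the upper bound follows from~\eqref{eqSum}. If $\lam_c\le\lam\le L\lam_c$, then $P(\lam\Delta)=(\frac12+o(1))L^2$. So~\eqref{eqMax} gives
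\[
p(\lam)\le\tfrac12\lam(d+1)+4\gamma L^2\le(1+8\gamma)\cdot\tfrac12\lam(d+1)\,,
\]
and $\gamma$ is arbitrarily small.

\subsection{Proof of Theorem~\ref{thmTransition} and Theorem~\ref{thmGeneral}(3)}
Only the estimates for $|\bI|$ remain. We use $\E e^{h|\bI|}=Z(e^h\lam)/Z(\lam)$, with Markov's inequality for the tails and Jensen's inequality for the mean.

As a function of $h$, $P(e^h\lam\Delta)$ has derivative $W(e^h\lam\Delta)$ and second derivative in $[0,1]$. The fluid estimates thus follow from~\eqref{eqFluid} with $h=\pm d^{-c/2}$. The solid estimates for $t=1$ follow from~\eqref{eqSolid} with $h$ fixed, of either sign, and arbitrarily small.

For general $t$, \eqref{eqSum} gives $\log Z(\lam)=O((\lam_c+\lam)H)$ for $\lam\le2$. Also $\log Z(\lam)\ge\alpha N\log(1+\lam)=\Omega(\lam H)$ in this range. If $C$ is large and $C\lam_c\le\lam\le1$, it follows that $\log Z(\lam/C)\le\frac12\log Z(\lam)$ and $\log Z(2\lam)=O(\lam H)$. Take $e^h=1/C$ and $e^h=2$.\qed

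\subsection{Proof of Theorem~\ref{thmCount} and Theorem~\ref{thmGeneral}(1), (2)}
Choosing codewords one at a time gives $(1-2\rho)^m\binom Nm\le i_m\le\binom Nm$ for $\rho\le1/2$. This settles the range $\rho\le d^{-c/2}$, where $c\le1$ is small enough for Lemma~\ref{lemLower} and~\eqref{eqFluid}. For larger $\rho$, an error $O(d^{-c})$ in $\sigma$ is an error $O(md^{-c/2})$ in $\log i_m$. By Stirling's formula, $f(\rho)$ agrees with $\frac\Delta N\log[\binom Nme^{-m\rho/2}]$ to this accuracy when $\rho\le\rho_+$. All our upper bounds come from
\begin{equation}\label{eqChernoff}
\sigma\le p(\lam)-\rho\log\lam\,.
\end{equation}

\emph{The fluid range.} Let $\rho\le\rho_-$. Lemma~\ref{lemLower} gives $\sigma\ge f(\rho)-O(d^{-c})$. If $\rho\le\rho_--C_0$, then $\lam=\rho e^\rho/\Delta$ is at most $e^{-C_0}\lam_c$. So~\eqref{eqLegendre}, \eqref{eqFluid} and~\eqref{eqChernoff} give $\sigma\le f(\rho)+O(d^{-c})$, proving the first half of Theorem~\ref{thmGeneral}(2). For any $\rho\le\rho_-$, the choice $\lam=e^{-C_0}\rho e^\rho/\Delta$ gives $\sigma\le f(\rho)+C_0\rho+O(d^{-c})$. Thus $i_m=e^{O(m)}S(m)$. When $t=1$ we may take $C_0$ arbitrarily small, so $i_m=e^{o(m)}S(m)$.

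\emph{The coexistence range.} Let $\rho_-\le\rho\le\rho_+$, and put $\bar f(\rho)=P(\lam_c\Delta)-\rho\log\lam_c$. By~\eqref{eqLegendre} this is the tangent to $f$ at $\rho_-$. Taking $\lam=e^{-C_0}\lam_c$ in~\eqref{eqChernoff} gives
\[
\sigma\le\bar f(\rho)+C_0\rho+O(d^{-c})\,.
\]
At the other endpoint,
\[
f_*(\rho_+)-\bar f(\rho_+)=\rho_+\Big(1-t^2+\log\frac{2\alpha\Delta}{d^t}+o(1)\Big)\,.
\]
The last factor is $O(1)$. It is $o(1)$ when $t=1$, as then $2\alpha\Delta/d=\alpha(d+1)\to1$. Lemma~\ref{lemLower} therefore gives
\[
\sigma\ge\bar f(\rho)-\omega\cdot(\rho-\rho_-)-O(d^{-c})\,,
\]
where $\omega=O(1)$ in general and $\omega=o(1)$ for $t=1$. These two bounds give the required estimates for $i_m$. Moreover $f''\le-1$, so $\bar f(\rho)\ge f(\rho)+\frac12(\rho-\rho_-)^2$. This proves the second half of Theorem~\ref{thmGeneral}(2), with any fixed $C>0$ when $t=1$.

\emph{The solid range.} Let $\rho\ge\rho_+$. We have $i_m\ge\binom{\alpha N}m$. This is $e^{O(m)}\binom Hm$ if $m\le\alpha N/2$, and it is $e^{o(m)}\binom Hm$ if $t=1$ and $m\le(1-\eps)H$. For the upper bound take $\lam=m/(H-m)$. Then
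\[
H\log(1+\lam)=O(m),\qquad\log\binom Hm=H\log(1+\lam)-m\log\lam+O(d)\,.
\]
By~\eqref{eqSum}, $\log Z(\lam)=O((\lam_c+\lam)H)=O(m)$, and so $i_m\le e^{O(m)}\binom Hm$. If $t=1$, then $m\ge\lam_cH$, so $\lam_c\le\lam\le1/\eps$. Now~\eqref{eqSolid} gives $i_m\le e^{o(m)}\binom Hm$.\qed

\section{The structure of the solid phase}\label{secStructure}

We prove Theorem~\ref{thmStructure} by running the process from the proof of Lemma~\ref{lemMeanField} on $G$ itself. At the final time $x(1)=\lam\one_\bF$, so $g(1)=\lam\E|\bF|=\E|\bI|$. By Theorem~\ref{thmTransition} and the assumption $\lam=o(1)$, both $\E|\bI|$ and $\log Z$ equal $(1+o(1))\lam H$.

The function $g$ is nonincreasing by~\eqref{eqDerivative}, so~\eqref{eqIntegral} implies $g(1/2)-g(1)=o(\lam H)$. Using~\eqref{eqDerivative} again, there is $s\in[1/2,1]$ for which $x=x(s)$ satisfies
\[
\E\langle x,Ax\rangle=o(\lam H),\qquad\E\sum_vx_v\log(\lam/x_v)=g(s)-g(1)=o(\lam H)\,.
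\]
Put $y=x/\lam=\E_s\one_\bF$. The second estimate gives
\[
\E\|\one_\bF-y\|_1=2\,\E\sum_vy_v(1-y_v)\le2\,\E\sum_vy_v\log(1/y_v)=o(H)\,.
\]
The first estimate, together with~\eqref{eqBall} and $\|y\|_2^2\le\|y\|_1$, gives
\[
\E\|By-\one\|_2^2\le N-(d+1)\E|\bF|+2\,\E\langle y,Ay\rangle=o(N)+o(H/\lam)=o(N)\,.
\]
Each column of $B$ sums to $d+1$, so these bounds combine to give $\E\|B\one_\bF-\one\|_1=o(N)$. By Markov's inequality, $\|B\one_\bF-\one\|_1=o(N)$ with probability $1-o(1)$. The entry of $B\one_\bF$ at $v$ counts the elements of $\bF$ within distance one of $v$, and the entries sum to $(d+1)|\bF|$. Both conclusions follow.\qed

\end{document}
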